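\documentclass{amsart}
\usepackage{amsmath,amsthm,amssymb}

\newtheorem{thm}{Theorem}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{defi}[thm]{Definition}
\newtheorem{prop}[thm]{Proposition}

\newcommand{\rr}{{\mathbb{R}}}
\newcommand{\e}{\varepsilon}
\newcommand{\dd}{{\rm d}}
\newcommand{\vip}{\vskip.18cm}
\newcommand{\un}{{\mathbf 1}}
\newcommand{\cL}{{\mathcal{L}}}
\newcommand{\cG}{{\mathcal{G}}}
\newcommand{\cN}{{\mathcal{N}}}
\newcommand{\cE}{{\mathcal{E}}}
\newcommand{\cS}{{\mathcal{S}}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}

\begin{document}

\title[Collapse of the Keller-Segel particle system]{Collapse of the Keller-Segel particle system:\\ the Herrero-Vel\'azquez law and its breakdown}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{60K35, 60H10, 35B44}
\keywords{Keller-Segel equation, Stochastic particle systems, Type II blow-up, Collisions}

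\begin{abstract}
We consider $N$ planar Brownian particles with pairwise attraction $\theta/(Nr)$, the microscopic version of the Keller-Segel equation. For $\theta>2$, the system explodes at a finite time $\zeta$, when $\lceil 2N/\theta\rceil$ particles meet. We describe this collapse for large $N$, for every $\theta\in(2,4)$ and every initial distribution whose atoms are subcritical. To leading order in the exponent, the radius of the collapsing cluster follows the law $\sqrt{\zeta-t}\exp(-\sqrt{|\log(\zeta-t)|/2})$ that Herrero and Vel\'azquez found for the equation. It does so until $\zeta-t$ reaches $\exp(-(\frac12+o(1))\log^2N)$, far below any power of $N$. This threshold is sharp: afterwards, the radius is $\sqrt{(\zeta-t)/N}$ up to logarithmic factors. At explosion, the $j$-th closest particle outside the cluster lies at distance $\exp(-(\frac14+o(1))\log^2(N/j))$ from it.
\end{abstract}

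\maketitle

\section{Introduction and main results}

\subsection{The model}
Let $\theta>2$ and $N>3\theta$. The Keller-Segel particle system is formally
\begin{equation}\label{sde}
\dd X^i_t=\dd B^i_t-\frac\theta N\sum_{j\ne i}\frac{X^i_t-X^j_t}{|X^i_t-X^j_t|^2}\dd t,\qquad i=1,\dots,N,
\end{equation}
with independent planar Brownian motions $B^i$. We put
$$
k=\frac{2N}\theta,\qquad k_0=\lceil k\rceil,\qquad S_K(x)=\frac1{|K|}\sum_{i\in K}x^i,\qquad R_K(x)=\sum_{i\in K}|x^i-S_K(x)|^2,
$$
and we call $E_n$ the set of configurations in which no $n$ particles coincide.

\vip
The drift is too singular for \eqref{sde} to be read literally. We work with the $KS(\theta,N)$-process of Fournier-Tardy \cite[Proposition 2]{ft}. It is a diffusion in $E_{k_0}$ with life-time $\zeta$, built from a Dirichlet form, and $X_t$ has a density for all $t>0$ when $X_0\in E_2$. We need two facts from \cite[Theorem 5]{ft}, which hold a.s. when $X_0\in E_2$.

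\vip
\noindent (F1) The time $\zeta$ is finite, $X_{\zeta-}$ exists, and in this configuration some point $x^*$ carries exactly $k_0$ particles. We call $K_0$ the set of their labels.

\noindent (F2) Before $\zeta$, a point that carries at least $3$ particles carries at least $k_0-2$.

\subsection{Motivation}
The system \eqref{sde} is meant to approximate the Keller-Segel equation
\begin{equation}\label{pde}
\partial_tf=\frac12\Delta f+\theta\,{\rm div}\Big(f\,\Big(\frac x{|x|^2}\star f\Big)\Big),
\end{equation}
whose mass in the usual normalization is $4\pi\theta$. The two models are known to collapse in quite different ways. In the stable blow-up of \eqref{pde}, a mass $2/\theta$ concentrates at time $T$ at the scale
\begin{equation}\label{hv}
\sqrt{T-t}\,\exp\Big(-\sqrt{|\log(T-t)|/2}\Big),
\end{equation}
up to a constant factor. For fixed $N$, on the other hand, $R_{K_0}(X_t)$ ends its life like a squared Bessel process, so that the cluster shrinks essentially like $\sqrt{\zeta-t}$, amid a cascade of collisions of $k_0-1$ particles \cite{ft}.

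\vip
The limits $N\to\infty$ and $t\to\zeta$ therefore cannot commute. Do the particles follow \eqref{hv} at all? If so, until when, and what configuration do they leave behind? We answer these questions for $\theta\in(2,4)$, that is for all masses between $8\pi$ and $16\pi$.

\subsection{Main result}
When $\theta<4$, we have $N<2k_0$, so that $x^*$ and $K_0$ are unique. We define
$$
\rho_j(t)=\min_{|K|=k_0+j}R_K(X_t)\qquad\hbox{and}\qquad\lambda(t)=\sqrt{\rho_0(t)/k_0}.
$$
Thus $\lambda(t)$ is the mean square radius of the tightest group of $k_0$ particles. We denote by $r_1\le\dots\le r_{N-k_0}$ the distances $|X^i_{\zeta-}-x^*|$, $i\notin K_0$, in increasing order.

\begin{thm}\label{main}
Let $\theta\in(2,4)$. For each $N$, start the $KS(\theta,N)$-process from a point of $E_2$. Assume that $N^{-1}\sum_i\delta_{X^i_0}$ converges weakly to a probability measure with no atom of mass $2/\theta$ or more. For every $\beta\in(0,1/4)$ there is $h>0$ such that, for all large $N$, the following holds with probability at least $1-\beta$.
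\vip
(i) For all $t\in[0,\zeta)$ such that $\exp(-(\frac12-\beta)\log^2N)\le\zeta-t\le h$,
$$
(1-\beta)\sqrt{\frac{|\log(\zeta-t)|}2}\le\log\frac{\sqrt{\zeta-t}}{\lambda(t)}\le(1+\beta)\sqrt{\frac{|\log(\zeta-t)|}2}.
$$

(ii) For all $t\in[0,\zeta)$ such that $\zeta-t\le\exp(-(\frac12+\beta)\log^2N)$,
$$
\Big|\log\frac{N\lambda^2(t)}{\zeta-t}\Big|\le9\log|\log(\zeta-t)|.
$$

(iii) For all $1\le j\le hN$,
$$
\Big(\frac14-\beta\Big)\log^2\frac Nj\le\log\frac1{r_j}\le\Big(\frac14+\beta\Big)\log^2\frac Nj.
$$

(iv) No three particles coincide before time $\zeta-\exp(-(\frac12-\beta)\log^2N)$.
\end{thm}

\subsection{Comments}
The number $h$ does not depend on $N$. No symmetry, moment or entropy condition is imposed, and the initial data need not be close to a blow-up profile.

\vip
By (iii), $\log(1/r_1)/\log^2N\to1/4$ in probability. It is shown in \cite{ft} that $r_1>0$. We see that this gap is smaller than any power of $N$. By (iv), the multiple collisions of \cite{ft} all take place in a final time window which is also smaller than any power of $N$.

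\vip
The estimates are sharp at the level of the exponent only. We obtain neither prefactors nor the fluctuations of $\log r_1$. We do not treat $\theta\ge4$, where \eqref{pde} has solutions that collapse according to another law \cite{cgmn2}.

\subsection{References}
The first blow-up solutions of the type \eqref{hv} are due to Herrero-Vel\'azquez \cite{hv}. Their stability was proved by Rapha\"el-Schweyer \cite{rs} in the radial case, and by Collot-Ghoul-Masmoudi-Nguyen \cite{cgmn} in general, with the sharp constant. Buseghin-D\'avila-del Pino-Musso \cite{bdpm} give another construction. Mizoguchi \cite{m} showed that all radial solutions obey \eqref{hv}. See Buseghin-Collot \cite{bc} for a recent account.

\vip
The system \eqref{sde} has been studied by Cattiaux-P\'ed\`eches \cite{cp}, Fournier-Jourdain \cite{fj} and Fournier-Tardy \cite{ft}, the last being the closest work to the present one. Tardy \cite{t2} recently gave a pathwise construction of the process and proved uniqueness in law. For mean-field limits when $\theta\le2$, see \cite{fj}, Bresch-Jabin-Wang \cite{bjw} and Tardy \cite{t1}. We know of no earlier result on the rate of collapse, or on the final configuration, when $N\to\infty$.

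\vip
Several tools are borrowed. The symmetrized weak formulation with a defect measure comes from Poupaud \cite{p} and Dolbeault-Schmeiser \cite{ds}. Gaussian test functions were used for \eqref{pde} by Wei \cite{w}. Step 1 of the proof of Proposition~\ref{entrance} is a version of the mass quantization of Suzuki \cite{s}, whose use of parabolic scaling limits we follow. The spherical normalization of Section~\ref{isol} is that of \cite{ft}.

\subsection{Originality and difficulties}
A convergence rate towards \eqref{pde} cannot give Theorem~\ref{main}. The fluctuations of the empirical measure are of order $N^{-1/2}$, and we have to follow the particles on much smaller scales. So we never compare them with a solution of \eqref{pde}. Instead, we derive the law \eqref{hv} from a few linear statistics, recentered and rescaled about $\log^2N$ times. This works until only $(\log\log N)^3$ particles remain in excess of $k$. Noise dominates for the last few particles, which require a separate argument.

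\subsection{Plan of the paper}
Section~\ref{nota} contains the notation and Section~\ref{ideas} the heuristics. In Section~\ref{expa}, we expand the generator near a critical Dirac mass. Section~\ref{step} goes from one scale to the next, Section~\ref{isol} deals with the last particles, and Section~\ref{iter} proves the theorem for well-prepared configurations. Section~\ref{limit} shows that such configurations always appear. We conclude in Section~\ref{concl}.

\section{Notation}\label{nota}

\subsection{It\^o's formula}
A smooth function $\Phi$ on an open set $O\subset E_{k_0}$ is called \emph{admissible} if $\nabla_{x^i}\Phi=\nabla_{x^j}\Phi$ on $\{x^i=x^j\}$ for all $i,j$. In that case,
$$
\cL\Phi=\frac12\Delta\Phi-\frac1k\sum_{i\ne j}\frac{(x^i-x^j)\cdot(\nabla_{x^i}\Phi-\nabla_{x^j}\Phi)}{|x^i-x^j|^2}
$$
is locally bounded.

\begin{lemma}\label{ito}
If $\Phi$ is admissible on $O$, then, while $X$ is in $O$, $\Phi(X_t)$ is a continuous semimartingale with drift $\cL\Phi(X_t)\dd t$ and bracket $|\nabla\Phi(X_t)|^2\dd t$.
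\end{lemma}

\begin{proof}
Suppose first that $\Phi$ has compact support. Then $\cL\Phi$ stays bounded, uniformly in $\alpha>0$, when the denominators are replaced by $|x^i-x^j|^2+\alpha$. Under this condition, \cite[Remark 8 and Lemma B.2]{ft} state that $\Phi(X_t)-\int_0^t\cL\Phi(X_s)\dd s$ is a martingale for quasi-every starting point. Since $X_s$ has a density, the martingale property holds after any $s>0$, and hence from time $0$. Applying it to $\Phi^2$ gives the bracket. The general case follows by localization, because a radial bump centered at any configuration is admissible if its radius is small enough.
\end{proof}

\subsection{States}
A \emph{state} is a pair $(\mu,\pi)$ of nonnegative measures. Here $\mu$ is a measure on $\rr^2$ with mass at most $2$, and $\pi$ is a measure on $\{(x,x',e)\in\rr^2\times\rr^2\times\mathbb S^1:(x-x')\wedge e=0\}$ whose $(x,x')$-marginal is $\mu\otimes\mu$. We set
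$$
\cG\psi=\frac12\la\mu,\Delta\psi\ra-\la\pi,H_\psi\ra,\qquad H_\psi(x,x',e)=\int_0^1\nabla^2\psi(x'+s(x-x'))[e,e]\,\dd s.
$$
For $x\ne x'$, we have $H_\psi=(\nabla\psi(x)-\nabla\psi(x'))\cdot(x-x')/|x-x'|^2$.

\vip
The state of the particle system is $\mu_t=k^{-1}\sum_i\delta_{X^i_t}$, where the pair $(i,j)$ gets the direction $e$ of $X^i_t-X^j_t$ if $i\ne j$, and a uniform direction if $i=j$. The total mass is $\theta/2\in(1,2)$, and the critical mass is $1$. By Lemma~\ref{ito},
\begin{equation}\label{lin}
\dd\la\mu_t,\psi\ra=\Big[\cG_t\psi+\frac1{2k}\la\mu_t,\Delta\psi\ra\Big]\dd t+\dd M_t,\qquad\dd\la M\ra_t=\frac1k\la\mu_t,|\nabla\psi|^2\ra\dd t.
\end{equation}
This formula is invariant under translations and Brownian scaling.

\subsection{Some functionals}
We always write $y=|x|^2/2$ and $y'=|x'|^2/2$. We fix a smooth $\chi:\rr_+\to[0,1]$ with $\chi=1$ on $[0,1]$ and $\chi=0$ on $[2,\infty)$. For $\sigma>0$, let
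\begin{gather*}
W_\sigma=\sigma\big(1-\la\mu,e^{-y/\sigma}\ra\big),\qquad m_\sigma=-\partial_\sigma W_\sigma=\la\mu,(1+y/\sigma)e^{-y/\sigma}\ra-1,\\
V_\sigma=W_\sigma+\sigma m_\sigma=\la\mu,ye^{-y/\sigma}\ra.
\end{gather*}
Since $\partial_\sigma m_\sigma=\sigma^{-3}\la\mu,y^2e^{-y/\sigma}\ra$, the function $m_\sigma$ is nondecreasing and $W_\sigma$ is concave. For $p\ge1/2$, we measure the distance from $\mu$ to $\delta_0$ by
$$
\cN_p=|W_1|+\la\mu,\omega_p(y)\ra,\qquad\omega_p(y)=y(1+y)^{-p-1},\qquad\cN=\cN_{1/2}\ge\cN_p.
$$
Let $D=|x\wedge e|=|x'\wedge e|$ be the distance from the origin to the line through $x$ with direction $e$, and let
$$
b=\la\mu,x\chi(y)\ra,\qquad P=\la\pi,D^2\chi(y)\chi(y')\ra,\qquad\Pi=P-|b|^2/2.
$$
Clearly $P+|b|^2\le C\cN_p$. If $\phi$ is smooth and $\phi=O((1+y)^{-p})$, then $\phi-\phi(0)e^{-y}=O(\omega_p)$, so that
\begin{equation}\label{basic}
\la\mu,\phi(y)\ra=\phi(0)+O(\cN_p).
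\end{equation}
Likewise, $\la\mu,x\phi(y)\ra=\phi(0)b+O(\cN_p)$ if $\phi=O((1+y)^{-p-1/2})$.

\vip
A quantity is computed \emph{at center $z$ and scale $\tau$} by first applying $x\mapsto(x-z)/\sqrt\tau$ to the state. At scale $\sigma\le5$, the value of $\cN_p$ is at most $C\cN_p/\sigma$.

\begin{defi}\label{reg}
Suppose that $\mu(\{z\})<1<\mu(\rr^2)$, and let $\tau$ be the unique solution of $\la\mu,e^{-|x-z|^2/(2\tau)}\ra=1$. At center $z$ and scale $\tau$, we have $W_1=0$, and we put
$$
m=m_1=V_1,\qquad L=\log(1/m),\qquad\e=\la\mu,y^2e^{-y/4}\ra/m.
$$
The pair $(\mu,z)$ is called $C_0$-regular if, at this center and scale, $\cN<C_0m$ and $|b|<m^{3/4}$.
\end{defi}

This is an open condition on $(\mu,z)$ for the weak topology, and $\tau$ and $m$ are continuous functions of $(\mu,z)$.

\section{Main ideas of the proofs}\label{ideas}

This section is informal and is not used later.

\subsection{The law \eqref{hv}}
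Near collapse, $\mu_t$ is locally close to $\delta_0$. The distance from the core to an outside particle is then a Bessel process of dimension $-2$, and $\sigma e^{-y/\sigma}$, with $\sigma=T-t$, solves the corresponding backward equation. The only nonlinear effect that matters is the emission of particles by the core, which is measured by $P$. For $\sigma\gg\lambda^2$,
$$
\partial_tW_\sigma\simeq\partial_\sigma W_\sigma-P/\sigma,\qquad\partial_tm_\sigma\simeq\partial_\sigma m_\sigma-P/\sigma^2.
$$
Let $\tau=\zeta-t$ and let $m$ be the excess mass within distance $\sqrt\tau$. The virial identity gives $\lambda^2\simeq2m\tau$, so the range $\lambda^2<\sigma<\tau$ has logarithmic length $L=\log(1/m)$. Each scale in this range carries the same share of the second moment, whence $P\simeq m\tau/L$. Thus $\dot m\simeq-m/(L\tau)$, that is $L^2\simeq2\log(1/\tau)$. This is \eqref{hv}.

\subsection{The breakdown}
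There are $km$ particles in excess, so the mechanism stops when $L\simeq\log N$, that is when $\log(1/\tau)\simeq\frac12\log^2N$. A particle that escapes when the remaining time is $\tau$ ends at a distance of order $\sqrt\tau$ from $x^*$. This explains (iii).

\subsection{The last particles}
In an isolated cluster with at least $k_0+1$ particles, the normalized fourth moment is, up to a negligible error, a bounded submartingale whose drift dominates the emission. As the emission rate is at least of order $1/\log N$, such a cluster cannot shrink for long without exploding.

\subsection{General initial data}
We pass to the limit $N\to\infty$ and consider the first time when a critical atom appears. The excess mass could a priori vanish faster than \eqref{hv} predicts. We exclude this by a lower bound on the mass around the atom.

\section{Expansion near a critical Dirac mass}\label{expa}

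This section concerns an arbitrary state $(\mu,\pi)$.

\begin{lemma}\label{expansion}
Let $p\ge1/2$ and let $f$ be smooth on $\rr_+$, with $f^{(j)}=O((1+y)^{-p-j})$ for $0\le j\le4$. Then, with constants depending only on $p$ and $f$,
$$
\cG[f(y)]=\la\mu,yf''-f'\ra+f'(0)+f''(0)\Pi+O\big((\cN_p+|b|)\cN\big).
$$
In particular $\cG[f(y)]=O(\cN_p+|b|\cN)$. Moreover, $\cG[x\chi(y)]=O(\cN)$.
\end{lemma}

\begin{proof}
Write $g[y,y']=\int_0^1g'(y'+s(y-y'))\dd s$ for divided differences. We have
$$
H_{f(y)}=\frac{f'(y)+f'(y')}2+\frac14f'[y,y']\,((x+x')\cdot e)^2
$$
and $((x+x')\cdot e)^2=2y+2y'+2x\cdot x'-4D^2$. This gives the identity
\begin{equation}\label{H}
H_{f(y)}=(yf')[y,y']+f'[y,y']\Big(\frac{x\cdot x'}2-D^2\Big).
\end{equation}

Let $\Gamma=(yf')[\cdot,\cdot]$ and $q=p$, or $\Gamma=f'[\cdot,\cdot]$ and $q=p+1$. For $y'\le y$, the integral formula shows that $\Gamma$, $\partial_y\Gamma$, $\partial_{y'}\Gamma$ and $\partial_y\partial_{y'}\Gamma$ are $O((1+y')^{-q}(1+y)^{-1})$. Put $\Gamma_0(y)=\Gamma(y,0)-\Gamma(0,0)\chi(y)=O(\omega_1(y))$. Separating the cases $y\le1$, $y'\le1\le y$ and $1\le y'$, we find, for $y'\le y$,
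$$
\Gamma(y,y')=\Gamma(0,0)\chi(y)\chi(y')+\Gamma_0(y)\chi(y')+\Gamma_0(y')\chi(y)+O(\omega_q(y')\omega_1(y)).
$$

For the first kernel, $\Gamma(y,0)=f'(y)$. By \eqref{basic}, $\la\mu,\chi\ra=1+O(\cN_p)$ and $\la\mu,f'\ra=f'(0)+O(\cN_p)$. Hence
\begin{align*}
\la\pi,(yf')[y,y']\ra&=2\la\mu,\chi\ra\la\mu,f'\ra-\la\mu,\chi\ra^2f'(0)+O(\cN_p\cN)\\
&=2\la\mu,f'\ra-f'(0)+O(\cN_p\cN).
\end{align*}
For the second kernel, the bounds $|x|\omega_1\le C\omega_{1/2}$ and $|x|\omega_{p+1}\le C\omega_p$ give
$$
\la\pi,f'[y,y']\,x\cdot x'\ra=f''(0)|b|^2+O\big((\cN_p+|b|)\cN\big).
$$
For $y'\le y$, we also have $|f'[y,y']-f''(0)\chi(y)\chi(y')|\le C(1+y')^{-p-1}\omega_1(y)$ and $D^2\le2y'$. Thus $\la\pi,f'[y,y']D^2\ra=f''(0)P+O(\cN_p\cN)$. Since $\frac12\Delta f(y)=f'+yf''$, the expansion follows. The bound on $\cG[f(y)]$ then comes from \eqref{basic}.

\vip
Finally, for $\psi=x\chi(y)$, the Laplacian is supported in an annulus, $H_\psi$ vanishes when $y,y'\le1$, and $|H_\psi|\le C/(1+|x|+|x'|)$.
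\end{proof}

We apply this at scale $\sigma\le5$. Replacing $\chi(y)$ by $\chi(y/\sigma)$ changes $b$ by $O(\cN_p/\sqrt\sigma)$ and $P$ by $O(\cN_p^2/\sigma)$. Let $\cE_\sigma=(\cN_p/\sigma+|b|/\sqrt\sigma)\cN/\sigma$. With the obvious meaning for $\cG W_\sigma$ and $\cG m_\sigma$, the choices $f=e^{-y}$ and $f=(1+y)e^{-y}$ yield
\begin{equation}\label{Wm}
\cG W_\sigma=\partial_\sigma W_\sigma-\frac\Pi\sigma+O(\cE_\sigma),\qquad\cG m_\sigma=\partial_\sigma m_\sigma-\frac\Pi{\sigma^2}+O\Big(\frac{\cE_\sigma}\sigma\Big).
\end{equation}
For $\sigma_1\in(0,1)$, we introduce $I=\int_{\sigma_1}^1\sigma m_\sigma\dd\sigma$, which is $O(\cN_p)$. Since $\sigma\partial_\sigma m_\sigma=\partial_\sigma V_\sigma$,
\begin{equation}\label{I}
\cG I=V_1-V_{\sigma_1}-\Pi\log\frac1{\sigma_1}+O\Big(\Big(\frac{\cN_p}{\sigma_1}+\frac{|b|}{\sqrt{\sigma_1}}\Big)\cN\Big).
\end{equation}
The test function of $I$ is $-\varphi(y)$ plus a constant, where $\varphi(0)=0$ and
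\begin{equation}\label{phi}
\varphi'(y)=\int_{\sigma_1}^1\frac y\sigma e^{-y/\sigma}\dd\sigma,\qquad|\varphi'(y)|+|y\varphi''(y)|\le Cy\log(2+1/y)e^{-y/2},
\end{equation}
uniformly in $\sigma_1$.

\vip
To use \eqref{I}, we must control $V_{\sigma_1}$. Let $v_\sigma=\la\mu,(y/\sigma)\un_{y\le\sigma}\ra$. If $\sigma_2=A\sigma_1$ with $A\ge1$, then
\begin{equation}\label{Vv}
V_{\sigma_1}\le\sigma_2v_{\sigma_2}+Ce^{-A/2}\cN.
\end{equation}
The next lemma will show that $v_{\sigma_2}$ is small on average when $P$ is small. The reason is that $P$ only vanishes for measures carried by a line, and diffusion destroys alignment.

\begin{lemma}\label{prod}
Let $\Psi(x)=|x|^2\chi(y)\,x\otimes x$ and $Q=\la\mu,\Psi\ra$, and let ${\rm adj}\,Q$ be the adjugate matrix. Then
$$
{\rm tr}\big({\rm adj}\,Q\;\cG\Psi\big)\ge v_1^3-C\la\pi,D^2\un_{y,y'\le8}\ra^{1/2}.
$$
\end{lemma}

\begin{proof}
Put $g(x)=|x|^2\chi(y)$, which is supported in $\{|x|\le2\}$, and $\psi_a(x)=(x\wedge a)^2g(x)$. The left-hand side equals $\int g(a)\cG\psi_a\,\mu(\dd a)$. For $|a|\le2$, we have $|\nabla\psi_a|\le C|x\wedge a|\un_{|x|\le2}$ and
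$$
\nabla^2\psi_a[e,e]=2(e\wedge a)^2g(x)+O(|x\wedge a|\un_{|x|\le2}).
$$
Hence $\frac12\Delta\psi_a=|a|^2g+O(|x\wedge a|\un_{|x|\le2})$. Also $|x||e\wedge a|\le|a||x\wedge e|+|x\wedge a|$, so that $|\nabla^2\psi_a[e,e]|\le C(|x\wedge e|+|x\wedge a|)$. We use the Hessian when $|x|,|x'|\le4$ and the gradient otherwise, and get
$$
|H_{\psi_a}|\le C\big(D\un_{|x|,|x'|\le4}+|x\wedge a|\un_{|x|\le4}+|x'\wedge a|\un_{|x'|\le4}\big).
$$
Since $|x\wedge x'|=D|x-x'|$, the errors, once integrated in $a$, are bounded by $C\la\pi,D\un_{y,y'\le8}\ra$. The main term is $\la\mu,|x|^2g\ra\la\mu,g\ra\ge v_1^3$. The Cauchy-Schwarz inequality completes the proof.
\end{proof}

Let $F_\sigma$ be $\sigma$ times the value of $\det Q$ at scale $\sigma\le1/8$, so that $|F_\sigma|\le C\sigma$. For the particle system, \eqref{lin} and Lemma~\ref{prod} show that $F_\sigma$ has a bracket of at most $C\dd t/k$ and a drift of at least
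\begin{equation}\label{F}
v_\sigma^3-C\sqrt{P/\sigma}-C/k.
\end{equation}

\section{From one scale to the next}\label{step}

For a regular pair and $\gamma>0$, we write $m^\pm$ for the value of $m_{1\pm\gamma}$ at center $z$ and scale $\tau$. For $\gamma\le1/2$, we have $m^\pm=m(1+O(\gamma\e))$, and $\e=O(C_0)$.

\begin{prop}\label{onestep}
Let $\theta\in(2,4)$ and $C_0\ge6$. There are $\delta\in(0,1/10)$ and $c,C>0$, depending only on $\theta$ and $C_0$, with the following property. Let $\gamma\in(0,\delta/2]$. Suppose that at some stopping time before $\zeta$, and for some $z$ known at that time, the pair $(\mu,z)$ is $C_0$-regular, with $m<1$ and
$$
\eta:=\max\{1/L,(km)^{-1/4}\}\le c\gamma.
$$
Translate and rescale so that this time is $0$, $z=0$ and $\tau=1$, and set $t_1=1-\delta$. With conditional probability at least $1-Ce^{-c\sqrt{km}}$, the following holds.
\vip
(a) We have $\zeta>t_1$, and $(\mu_{t_1},\tilde z)$ is $C_0$-regular for $\tilde z=b(t_1)$. Its parameters satisfy $|\tilde\tau-\delta|\le C\eta$, $|\tilde m/m-1|\le C\eta$ and $\tilde\e\le\e/2+C\eta$.
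\vip
(b) For $t\le t_1$, we have $\rho_0(t)\le Ckm$, and $R_K(X_t)\ge ckm$ whenever $|K|\ge k-3$.
\vip
(c) If $\e\le c$, then $\zeta<2$ and $r_j\le C$ for $j\le ckm$. Moreover, for $j\ge Ckm$, we have $r_j\ge c$ and $\inf_{[0,\zeta)}\rho_j\ge c$.
\vip
(d) We have $|\xi^\pm|\le C\eta$ and
$$
\pm\Big(\frac{\tilde m^\pm}{m^\pm}-1+\frac{\log(1/\delta)}L-\xi^\pm\Big)\le\frac CL\big(\gamma+\sqrt\e+\eta^{1/30}\big).
$$
Here $\xi^\pm$ are random variables known at time $t_1$, with conditional mean $0$ and conditional variance at most $C/(km)$.
\end{prop}

\begin{proof}
We write $C_*$ for numerical constants. The other constants may depend on $\theta$, $C_0$ and $\delta$. We use $p=1/2$ and put
$$
\nu=\e m\le C_*C_0m,\qquad A=\eta^{-1/15},\qquad\sigma_1=Am,\qquad\sigma_2=A^2m.
$$
Note that $1/k\le\eta^4m$, that $\sqrt m\le C\eta/L$ and that $A\le L$.

\vip
{\it Step 1. A priori bounds.}
Let $\varrho$ be the minimum of $\zeta$, of $2$, and of the first time when $\cN\ge C_1C_0m$. The numerical constant $C_1$ is chosen below. Consider the martingale parts, stopped at $\varrho$, of
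$$
W_1,\qquad\la\mu,\omega_{1/2}\ra,\qquad I,\qquad W_{T-t}(t),\qquad m_{T-t}(t).
$$
Here $T$ runs over $(\eta\mathbb N\cup\{1\pm\gamma\})\cap[\delta/4,4]$, and the last two processes are also stopped when $T-t=\delta/4$. By \eqref{lin} and \eqref{phi}, all the brackets are at most $Cm/k$. The martingale parts of $b$ and $F_{\sigma_2}$ have brackets at most $C/k$. By the exponential inequality, outside an event of probability $C\eta^{-1}e^{-c\eta^2km}\le Ce^{-c\sqrt{km}}$, the martingales of the first family stay below $\eta m$ in absolute value, and the last two stay below $\sqrt{\eta m}$. From now on we discard this event.

\vip
By Lemma~\ref{expansion}, $\cN(t)\le C_0m+2\eta m+C_*\int_0^t(\cN+1/k)$ for $t<\varrho$. If $C_1$ is large enough, Gronwall's lemma gives $\varrho=\zeta\wedge2$. The drift of $b$ is $O(\cN)$. Hence, for $t<\zeta\wedge2$,
\begin{equation}\label{apriori}
\cN(t)\le C_*C_0m,\qquad|b(t)|^2\le C\eta m.
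\end{equation}

{\it Step 2. Transport.}
Integrating \eqref{I} in time, we get
\begin{equation}\label{area}
\log\frac1{\sigma_1}\int_0^t\Pi=\int_0^t(V_1-V_{\sigma_1})-I(t)+I(0)+O(m\eta^{1/30}).
\end{equation}
The right-hand side is $O(m)$, and $\log(1/\sigma_1)\ge L/2$. So $|\int_0^t\Pi|\le Cm/L$ and, by \eqref{apriori},
\begin{equation}\label{smallP}
\int_0^t(P+|\Pi|)\le C\eta m.
\end{equation}
Let $w(\sigma)=W_\sigma(0)$. Then $w(1)=0$, $w'(1)=-m$, and $0\le-w''\le8\nu$ on $[1/2,4]$. We apply \eqref{Wm} along $\sigma=T-t$, and interpolate between the values of $T$, using that $W_\sigma$ and $m_\sigma$ are $Cm$-Lipschitz for $\sigma\in[\delta/4,4]$. For $t<\zeta\wedge2$ and $\delta/2\le\sigma\le4-t$, we obtain
\begin{equation}\label{transp}
W_\sigma(t)=w(\sigma+t)+O(\eta m),\qquad m_\sigma(t)=-w'(\sigma+t)+O(\eta m).
\end{equation}
In particular,
\begin{equation}\label{V1}
V_1(t)=m(1-t)+O(\nu+\eta m).
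\end{equation}
We use a superscript $z$ when the center is moved to $z$. For $|z|\le C\sqrt m$ and $\sigma\in[\delta/2,4]$, Taylor's formula and \eqref{basic} give
\begin{equation}\label{shift}
W^z_\sigma=W_\sigma-z\cdot b+|z|^2/2+O(m^{3/2}),\qquad m^z_\sigma=m_\sigma+O(m^{3/2}).
\end{equation}

{\it Step 3. Proof of (b) and (c).}
Let $|K|\ge k-3$ and $t<\zeta\wedge2$. The set $\{y\le1\}$ contains $k(1+O(m))$ particles, and $N=\theta k/2$ with $\theta<4$. So at least $ck$ particles of $K$ lie in it, which implies
\begin{equation}\label{SK}
|S_K|^2\le C(R_K/k+m).
\end{equation}
Suppose that $t\le t_1$ and $R_K\le km$, and take $\sigma=1-\delta/2-t$. If $\delta C_0$ is small enough, then $w(1-\delta/2)\ge\delta m/3$. By \eqref{transp} and \eqref{shift}, $W_\sigma^{S_K}\ge\delta m/4$. On the other hand, $W^{S_K}_\sigma\le(3+R_K/2)/k$ by definition. Hence $R_K\ge ckm$. By (F1), this also shows that $\zeta>t_1$.

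\vip
By concavity, $w(2+t)\le-m$, so that $\la\mu_t,e^{-y/2}\ra\ge1+m/3$ for all $t<\zeta\wedge2$. With \eqref{apriori}, we find a constant $R$ such that
\begin{equation}\label{count}
1+m/4\le\mu_t(y\le R)\le1+Cm,\qquad\la\mu_t,y\un_{y\le R}\ra\le Cm.
\end{equation}
This gives $\rho_0(t)\le Ckm$ and proves (b).

\vip
If $\e$ is small, \eqref{V1} and $V_1\ge0$ force $\zeta<2$. Then $|x^*|\le C\sqrt m$ by \eqref{SK}, and the bounds on $r_j$ follow from \eqref{count}. If $|K|\ge k$ and $R_K\le1/4$, then \eqref{SK} shows that all the particles of $K$ lie in $\{y\le1\}$. Hence $|K|\le k+Ckm$, which proves (c).

\vip
{\it Step 4. Proof of (a).}
In this step we work at time $t_1$ and center $\tilde z$, without changing the scale. By \eqref{apriori}, \eqref{transp} and \eqref{shift}, for $\delta/2\le\sigma\le\sigma'\le2$,
\begin{gather*}
|W_\sigma-m(\delta-\sigma)|\le C_*\nu(\sigma-\delta)^2+C\eta m,\qquad|m_\sigma-m|\le C_*\nu|\sigma-\delta|+C\eta m,\\
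m_{\sigma'}-m_\sigma\le C_*\nu(\sigma'-\sigma)+C\eta m.
\end{gather*}
For $\delta C_0$ small, the first line gives $\tilde\tau=\delta+O(\eta)$ and $\tilde m=m(1+O(\eta))$. Next,
$$
\tilde\e\tilde m\le C_*(m_{5\tilde\tau}-m_{4\tilde\tau})\le C_*\delta\nu+C\eta m,
$$
so that $\tilde\e\le\e/2+C\eta$ if $\delta$ is small.

\vip
We split the new value $\la\mu,\omega_{1/2}(y/\tilde\tau)\ra$ of $\cN$ into three parts. The region $y\le\tilde\tau$ contributes at most $3\tilde m$. The region $y>1$ contributes at most $C_*C_0\sqrt\delta\,m$, by \eqref{apriori}. For $\sigma=2^i\tilde\tau\le1$, the annulus $\sigma\le y\le2\sigma$ has mass at most $C_*(m_{2\sigma}-m_\sigma)\le C_*\nu\sigma+C\eta m$, and the weight on it is at most $(\tilde\tau/\sigma)^{1/2}$. In total,
$$
\tilde\cN\le3\tilde m+C_*C_0\sqrt\delta\,m+C\eta m<C_0\tilde m
$$
if $\delta$ is small. This fixes $\delta$. Finally, the choice $\tilde z=b(t_1)$ makes the new value of $b$ of order $m$, hence smaller than $\tilde m^{3/4}$.

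\vip
{\it Step 5. The emission rate.}
We return to the center $0$ and evaluate the terms of \eqref{area} for $t\le t_1$. By \eqref{F} and \eqref{smallP}, $\int_0^tv_{\sigma_2}^3\le C\sqrt\eta$. So \eqref{Vv} gives
$$
\int_0^tV_{\sigma_1}\le CA^2m\eta^{1/6}+Ce^{-A/2}m\le Cm\eta^{1/30}.
$$
By \eqref{transp}, $m_1(t)=m+O(\nu+\eta m)$ and
$$
\nu_t:=\la\mu_t,y^2e^{-y}\ra\le8(m_2(t)-m_1(t))\le C(\nu+\eta m).
$$
For $\sigma\le1$, the difference $m_1-m_\sigma$ is nonnegative and is bounded by both $Cm/\sigma$ and $\nu_t/\sigma^2$. It is therefore bounded by $C\sqrt{m\nu_t}\,\sigma^{-3/2}$. Thus $I(t)=m/2+O(m\sqrt{\e+\eta})$. Using \eqref{V1} and $\log A\le C\sqrt\eta\,L$, we arrive at
\begin{equation}\label{rate}
L\int_0^t\Pi=m\int_0^t(1-s)\dd s+O\big(m(\sqrt\e+\eta^{1/30})\big).
\end{equation}

{\it Step 6. Proof of (d).}
Let $T=1\pm\gamma$. We define $m^\pm\xi^\pm$ as the martingale part of $m_{T-t}(t)$ at time $t_1\wedge\varrho$. For this test function, the term $\la\mu,\Delta\psi\ra/(2k)$ in \eqref{lin} is $O(m/k)$. By \eqref{Wm},
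$$
m_{\delta\pm\gamma}(t_1)=m^\pm+m^\pm\xi^\pm-\int_0^{t_1}\frac{\Pi(s)\,\dd s}{(T-s)^2}+O(m^{3/2}).
$$
By \eqref{rate} and an integration by parts, the integral is
$$
\frac mL\Big(\log\frac1\delta+O(\gamma+\sqrt\e+\eta^{1/30})\Big).
$$
Since $\eta\le c\gamma$, we have $(1+\gamma)\tilde\tau\le\delta+\gamma$ and $(1-\gamma)\tilde\tau\ge\delta-\gamma$. As $m_\sigma$ is nondecreasing in $\sigma$, \eqref{shift} gives $\pm(\tilde m^\pm-m_{\delta\pm\gamma}(t_1))\le Cm^{3/2}$, and (d) follows.
\end{proof}

\section{Isolated clusters}\label{isol}

In this section, $\theta\in(2,4)$, $N$ is large, and
$$
J=\lceil(\log\log N)^4\rceil,\qquad\Lambda=\log^{3/2}N,\qquad d(n)=-2(n-1)(n-k)/k.
$$
Let $K$ be a set of $n\ge k_0$ particles. We say that $K$ is \emph{$a$-isolated} if $R_K\le2a/N$ and $R_{K\cup\{i\}}\ge a$ for all $i\notin K$. The other particles are then at distance at least $\sqrt a/2$ from the convex hull of $K$. So the force they create is $(C/a)$-Lipschitz on this hull, and the drift of $R_K$ is $d(n)+O(1/N)$. Its bracket is $4R_K\dd t$. Since $N<2k_0$, any other set of $n$ particles meets both $K$ and its complement. Hence $\rho_{n-k_0}=R_K$.

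\begin{lemma}\label{shrink}
Let $1\le j\le J$. Suppose that $R_K(X_s)=a/N$ at a stopping time $s<\zeta$, where $a>0$ and $K$ are known at time $s$ and $|K|=k_0+j$. Let $\varrho$ be the first time after $s$ when $R_K=2a/N$ or $\rho_{j+1}<a$, or $\zeta$ if there is none. Conditionally on the past at time $s$, the process $R_K$ reaches $2a/N$ by time $\varrho$ with probability at most $1/2$. It reaches $ae^{-\Lambda}$ before $\varrho$ with probability at most $CJ\log N/\Lambda$.
\end{lemma}

\begin{proof}
Put $n=|K|$ and $d=d(n)$. Since $n\ge k+1$, we have $-CJ\le d\le-2$. Up to time $\varrho$, the set $K$ is $a$-isolated, so $R_K$ is a nonnegative local supermartingale. This gives the first claim.

\vip
{\it Step 1. The normalized cluster.}
Let $U^i=(X^i-S_K)/\sqrt{R_K}$ for $i\in K$. For a symmetric function $\Phi$, we write the drift of $\Phi(U)$ as $\cS\Phi\,\dd t/R_K$. Let $\cL^K$ be the generator of the particles of $K$ alone, acting on centered configurations. In polar coordinates, its radial part is that of a Bessel process of dimension $d$. With $E=U\cdot\nabla$, we thus have
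\begin{equation}\label{S}
\cS\Phi=\cL^K\Phi-\frac12E^2\Phi-\frac{d-2}2E\Phi+O(|\nabla\Phi|/N),
\end{equation}
where the last term comes from the other particles.

\vip
We use Section~\ref{expa} for the state $\mu=k^{-1}\sum_{i\in K}\delta_{U^i}$. It is carried by $\{y\le1/2\}$, and it satisfies $b=0$ and $\cN\le CJ/k$. A direct computation gives
$$
\cL^K\sum_{i\in K}\psi(U^i)=k\cG\psi+\frac12\Big(1-\frac kn\Big)\la\mu,\Delta\psi\ra.
$$
Let $\phi_2=\sum_i|U^i|^4$ and $\phi_3=\sum_i|U^i|^6$. We apply Lemma~\ref{expansion} to functions equal to $4y^2$ and $8y^3$ on $[0,1]$. Since $d\le-2$,
\begin{align}
\cS\phi_2&=8kP-(2d+4)\phi_2+O(J^2/k)\ge8kP-CJ^2/k,\label{phi2}\\
\cS\phi_3&=6\phi_2-(3d+12)\phi_3+O(J^2/k)\ge6(\phi_2-\phi_3)-CJ^2/k.\label{phi3}
\end{align}

{\it Step 2. A bound on $\phi_2$.}
Let $q_i=R_{K\setminus\{i\}}/R_K=1-\frac n{n-1}|U^i|^2$. It is positive before $\zeta$, because $n-1\ge k_0$. At most one index satisfies $q_i\le1/10$. For this index, $U^i$ is at distance at least $1/2$ from the convex hull of the other $U^l$. So, by \eqref{S},
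$$
\cS q_i=d(n-1)-dq_i+O(1/k)\le CJq_i+C/k,
$$
and the bracket of $q_i$ is $4q_i(1-q_i)\dd t/R_K$.

\vip
Choose $g$ smooth and nondecreasing on $(0,1]$, equal to $\sqrt q-1$ on $(0,1/20]$ and to $0$ on $[1/10,1]$. Set $G=\sum_ig(q_i)$. If $q_i\le1/10$ for some $i$, It\^o's formula gives $\cS G\le-1+CJ^2q_i$, and we have $\phi_2-\phi_3\ge q_i/2$. Otherwise $\cS G=0$ and $\phi_2\le10(\phi_2-\phi_3)$. In both cases, $\phi_2\le-\cS G+CJ^2(\phi_2-\phi_3)$. With \eqref{phi3}, this gives
\begin{equation}\label{phi2b}
\phi_2\le\cS(CJ^2\phi_3-G)+CJ^4/k.
\end{equation}

{\it Step 3. A Lyapunov function.}
Take $A=J^3$, $\sigma_1=A/k$ and $\sigma_2=A^2/k$. Write $y_i=|U^i|^2/2$ and let $\Phi=\sum_i\varphi(y_i)$, with $\varphi$ as in \eqref{phi}. This function is bounded. We have $kV_1\ge e^{-1/2}/2>3/10$, and $k$ times the error in \eqref{I} is $O(J^2/A)$. By \eqref{phi}, the terms of \eqref{S} involving $E$ are at most
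$$
CJ\sum_iy_i^{3/2}\le CJ\sqrt{\phi_2}\le\frac1{20}+CJ^2\phi_2.
$$
Using also \eqref{Vv}, we find
$$
\cS\Phi\le-\frac14+A^2v_{\sigma_2}+kP\log k+CJ^2\phi_2+o(1).
$$
As in \eqref{F}, Lemma~\ref{prod} and \eqref{S} give $v_{\sigma_2}^3\le\cS F_{\sigma_2}+C\sqrt{kP}+CJA^2/k$. By Young's inequality, applied twice,
$$
A^2v_{\sigma_2}\le\frac1{10}+CA^6\cS F_{\sigma_2}+CA^{12}kP+o(1).
$$
Since $A^{12}=o(\log N)$, we conclude that
$$
\frac18\le\cS(CA^6F_{\sigma_2}-\Phi)+CkP\log N+CJ^2\phi_2.
$$
We bound the last two terms by \eqref{phi2} and \eqref{phi2b}. This produces a linear combination $\Theta$ of $F_{\sigma_2}$, $\Phi$, $\phi_2$, $\phi_3$ and $G$ such that $\cS\Theta\ge1$ and $|\Theta|\le C\log N$.

\vip
{\it Step 4.}
By optional stopping, the conditional expectation of $\int_s^\varrho\dd t/R_K$ is at most $C\log N$. The process $\log(2a/(NR_K))$ is nonnegative, starts from $\log2$, and has drift at most $CJ/R_K$. By Markov's inequality, it reaches $\Lambda/2$ before $\varrho$ with probability at most $CJ\log N/\Lambda$. The second claim follows.
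\end{proof}

\begin{prop}\label{last}
Let $\alpha>0$, let $s$ be a stopping time, and let $a\in(0,1)$ be known at time $s$. Put $a_1=ae^{-(J-1)\Lambda}$. Outside an event whose probability tends to $0$ as $N\to\infty$, uniformly in $s$ and $a$, the conditions $s<\zeta$, $\rho_0(s)\ge a$ and $\inf_{[s,\zeta)}\rho_J\ge a$ imply that
\vip
(a) $\inf_{[s,\zeta)}\rho_1\ge a_1$;
\vip
(b) the inequality of Theorem~\ref{main}-(ii) holds whenever $0<\zeta-t\le a_1^{1+\alpha}$.
\end{prop}

\begin{proof}
(a) Let $a_j=ae^{-(J-j)\Lambda}$ and fix $1\le j<J$. We follow the process from time $s$ until $\rho_{j+1}<a_{j+1}$ or until $\zeta$. Each time $\rho_j$ comes down to $a_{j+1}/N$, we apply Lemma~\ref{shrink} to the minimizing set, with $a_{j+1}$ in place of $a$. We then wait until $\rho_j=2a_{j+1}/N$ before starting again. The mean number of these attempts is at most $2$. So $\rho_j$ goes below $a_j$ with probability at most $CJ\log N/\Lambda$. We sum over $j$ and use that $J^2\log N/\Lambda\to0$.

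\vip
(b) Let $i_0$ be the first integer $i\ge10$ such that $i^42^{-i}\le a_1/N$. For $i\ge i_0$, let $T_i<\zeta$ be the first time after $s$ when $\rho_0=2^{-i}$, and let $K$ be the minimizing set. Let $\varrho$ be the first later time when $R_K=i^42^{-i}$ or $\rho_1<a_1$, or $\zeta$ if there is none. On $[T_i,\varrho)$, the set $K$ is $a_1$-isolated. As $d(k_0)\in(-2,0]$, the drift of $R_K$ lies in $[-3,1/2]$, and that of $\sqrt{R_K}$ is at most $-1/(4\sqrt{R_K})$.

\vip
Hence $R_K$ reaches $i^42^{-i}$ with probability at most $i^{-2}$, and the mean of $\varrho-T_i$ is at most $4i^22^{-i}$. By Doob's inequality, $R_K$ is halved within time $i^{-4}2^{-i}$ and before $\varrho$ with probability at most $Ci^{-4}$. We sum over $i\ge i_0$, noting that $i_0\to\infty$. Outside an event of vanishing probability, and when (a) holds, we get for all $i\ge i_0$
$$
\sup_{[T_i,\zeta)}\rho_0\le i^42^{-i},\qquad i^{-4}2^{-i}\le\zeta-T_i\le i^42^{-i}.
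$$
For $t\in[T_i,T_{i+1}]$, it follows that $ci^{-4}\le\rho_0(t)/(\zeta-t)\le Ci^8$ and $|\log(\zeta-t)|\sim i\log2$. This is the required inequality. It holds for all $t\ge T_{i_0}$, and $\zeta-T_{i_0}\ge a_1^{1+\alpha}$ for large $N$, because $\log(1/a_1)\ge\Lambda$.
\end{proof}

\section{Iteration}\label{iter}

\begin{prop}\label{prepared}
Let $\theta\in(2,4)$, $C_0\ge6$ and $\beta\in(0,1/4)$. There is $\bar m>0$ such that, for each $c_0>0$, there is $h>0$ with the following property. Fix $t_0\ge0$ and $z_0\in\rr^2$. Consider the event where $t_0<\zeta$ and $(\mu_{t_0},z_0)$ is $C_0$-regular, with $c_0<m<\bar m$ and $c_0<\tau<1/c_0$. On this event, outside a set whose probability tends to $0$ as $N\to\infty$, points (i), (ii) and (iii) of Theorem~\ref{main} hold, and (iv) holds for the times after $t_0$.
\end{prop}

\begin{proof}
Let $\ell=\log(1/\delta)$ and $M=(\log\log N)^3$. Let $\alpha>0$ be small compared to $\beta$. The constants in $O(\alpha)$ are numerical.

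\vip
{\it Step 1. Construction.}
We apply Proposition~\ref{onestep} repeatedly. This defines stopping times $t_{n+1}=t_n+(1-\delta)\tau_n$, centers $z_n$, and parameters $\tau_n,m_n,m_n^\pm,L_n,\e_n,\eta_n,\xi_n^\pm$. Let $n_1$ be the first $n$ with $km_n\le\log^4N$, and $n_2$ the first $n$ with $km_n\le M$. We perform step $n$ as long as $t_n<\zeta$, the pair $(\mu_{t_n},z_n)$ is $C_0$-regular, $M/(2k)\le m_n\le e^5\bar m$, and $n\le n_2\wedge\log^3N$. These conditions are known at time $t_n$. Once one of them has failed, we set $\xi_n^\pm=0$.

\vip
The probability that some performed step fails is at most $C\log^3N\,e^{-c\sqrt M}$, which tends to $0$. We discard this event.

\vip
The $\eta_n$ are uniformly as small as we wish if $\bar m$ is small and $N$ is large. By Proposition~\ref{onestep}-(a), $\e_n\le C2^{-n}+C\max_{i<n}\eta_i$. So we may choose $\gamma$ small, then $n_0$ large, then $\bar m$ small, so that $|L_n-L_0|\le1$ for $n\le n_0$ and so that, for $n\ge n_0$, point (c) applies and the right-hand side of (d) is at most $\alpha\ell/L_n$. Put $u_n^\pm=\log(1/m_n^\pm)$, so that $|u^\pm_n-L_n|\le1/2$. Taking logarithms in (d), we get for $n\ge n_0$
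\begin{equation}\label{rec}
u^+_{n+1}-u^+_n\ge\frac{(1-\alpha)\ell}{L_n}-\xi_n^+,\qquad u^-_{n+1}-u^-_n\le\frac{(1+2\alpha)\ell}{L_n}-\xi_n^-+2(\xi_n^-)^2.
\end{equation}

{\it Step 2. Up to $n_1$.}
The mean of $\sum_{n<n_1}(\xi_n^\pm)^2$ is at most $C/\log N$. By Doob's inequality, with probability tending to $1$, the terms of \eqref{rec} containing $\xi^\pm$ have partial sums bounded by $1$ up to $n_1$. Then $L_n\ge L_0-3$, so the constraint $m_n\le e^5\bar m$ is not violated. Let
$$
\Sigma_n=L_{n_0}+\sum_{i=n_0}^{n-1}\frac\ell{L_i}.
$$
Since we may assume $L_{n_0}\ge1/\alpha$, \eqref{rec} gives $L_n=(1+O(\alpha))\Sigma_n$. Hence $\Sigma_{n+1}^2-\Sigma_n^2=2\ell(1+O(\alpha))$, and
$$
L_n^2=(1+O(\alpha))\big(L_{n_0}^2+2\ell(n-n_0)\big)\qquad\hbox{for }n_0\le n\le n_1.
$$
In particular, $n_1$ is reached and is at most $C\log^2N$.

\vip
{\it Step 3. From $n_1$ to $n_2$.}
Here $L_n\le\log N$, and $\xi_n^+$ has conditional variance at most $C/M$. Let $i_N=\lceil M^{-1/2}\log^2N\rceil$. By Doob's inequality, with probability tending to $1$, for all $n_1\le n\le n_2\wedge(n_1+i_N)$,
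$$
L_n\ge L_{n_1}-1+\frac{\ell(n-n_1)}{2\log N}-M^{-2/3}\log N.
$$
Now $L_{n_1}=\log N-O(\log\log N)$, so the right-hand side exceeds $\log N$ when $n=n_1+i_N$. Therefore $n_2-n_1\le i_N=o(\log^2N)$, and $L_n\sim\log N$ for $n_1\le n\le n_2$.

\vip
By Proposition~\ref{onestep}-(a), $\log(\tau_n/\tau_{n+1})=(1+O(\alpha))\ell$. Also, $L_{n_0}$ and $|\log\tau_0|$ are bounded in terms of $c_0$. So there is a deterministic $n_*\ge n_0$, independent of $N$, such that
\begin{equation}\label{law}
L_n^2=(2+O(\alpha))\log\frac1{\tau_n}\quad\hbox{for }n_*\le n\le n_2,\qquad\log\frac1{\tau_{n_2}}=\Big(\frac12+O(\alpha)\Big)\log^2N.
\end{equation}
We may increase $n_*$ so that $L_n$ is as large as we wish for $n\ge n_*$. Both $m_{n_*}$ and $\tau_{n_*}$ are bounded below independently of $N$, and we take $h$ small compared to these lower bounds.

\vip
{\it Step 4. Points (i) and (iv).}
Let $t\in[t_n,t_{n+1}]$ with $n_*\le n<n_2$. By Proposition~\ref{onestep}, applied at steps $n$ and $n+1$, we have $c\tau_n\le\zeta-t\le2\tau_n$ and $cm_n\tau_n\le\lambda^2(t)\le Cm_n\tau_n$. Thus $\log(\sqrt{\zeta-t}/\lambda(t))=L_n/2+O(1)$, and (i) follows from \eqref{law}. By Proposition~\ref{onestep}-(b) and (F2), no three particles coincide during $[t_0,t_{n_2}]$. Since $\zeta-t_{n_2}\le2\tau_{n_2}$, we get (iv).

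\vip
{\it Step 5. Points (ii) and (iii).}
By Proposition~\ref{onestep}-(b)-(c) at step $n_2$, the conditions of Proposition~\ref{last} hold with $s=t_{n_2}$ and $a=c\tau_{n_2}$. Since $J\Lambda=o(\log^2N)$, we have $\log(1/a_1)=(\frac12+O(\alpha))\log^2N$. This proves (ii), and also that $r_1^2\ge\rho_1(\zeta-)\ge a_1$.

\vip
Let $J\le j\le hN$, and let $c,C$ be the constants of Proposition~\ref{onestep}-(c). In $[n_*,n_2]$, let $n$ be the first index with $Ckm_n\le j$, and $n'$ the last index with $ckm_{n'}\ge j$. Then $c\sqrt{\tau_n}\le r_j\le C\sqrt{\tau_{n'}}$. Since $m_{i+1}/m_i\in[1/2,2]$, both $L_n$ and $L_{n'}$ equal $\log(N/j)+O(1)$. So (iii) follows from \eqref{law}. For $j<J$, we use that $\sqrt{a_1}\le r_j\le r_J$ and $\log(N/j)\sim\log N$.
\end{proof}

\section{Limit solutions}\label{limit}

A \emph{solution} is a measurable family of states $(\mu_t,\pi_t)$ such that $\mu_t$ is weakly continuous and $\frac\dd{\dd t}\la\mu_t,\psi\ra=\cG_t\psi$ for all $\psi\in C_c^\infty(\rr^2)$. By approximation, the identity extends to $\psi\in C_b^2$, and to test functions whose center and radius are Lipschitz in time. We need no uniqueness or regularity result for such solutions.

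\begin{lemma}\label{pos}
There are numerical constants $c_1,C>0$ such that every solution has the following properties.
\vip
(i) Let $z_t\in\rr^2$ and $R_t>0$ be of class $C^1$, and let $\psi_t(x)=(1-|x-z_t|^2/R_t^2)_+^4$. As long as $\mu_t(B(z_t,2R_t))\le c_1$,
$$
\frac\dd{\dd t}\la\mu_t,\psi_t\ra\ge-C\big(R_t^{-2}+|\dot z_t|^2+\dot R_t^2\big)\la\mu_t,\psi_t\ra.
$$

(ii) If the total mass is not an integer, then each open ball has positive $\mu_t$-measure for a dense set of times $t$.
\end{lemma}

\begin{proof}
(i) By scaling, we may suppose that $z_t=0$ and $R_t=1$ at the time considered. Write $\psi=g^4$ with $g=(1-|x|^2)_+$. Then $\frac12\Delta\psi=24g^2-32g^3$. If $|x|,|x'|<2$, we have $|H_\psi|\le C(g^2(x)+g^2(x'))$. Otherwise, $|H_\psi|\le C(g^3(x)+g^3(x'))$. Also $|\partial_t\psi|\le8(|\dot z|+|\dot R|)g^3$. The derivative is therefore at least
$$
(24-Cc_1)\la\mu,g^2\ra-C(1+|\dot z|+|\dot R|)\la\mu,g^3\ra,
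$$
and Young's inequality concludes.

\vip
(ii) Call a point heavy at time $t$ if it is an atom of $\mu_t$ of mass at least $c_1/2$. There are finitely many such points. Suppose that the support of $\mu_t$ contains a point that is not heavy. Join it to the given ball by a smooth path avoiding the heavy points. By compactness and weak continuity, small balls centered on this path have mass at most $c_1$ at all times close to $t$. Moving a small bump along the path, we see from (i) that the given ball is charged at times arbitrarily close to $t$.

\vip
It remains to exclude that, on a whole time interval, $\mu_t$ consists only of heavy atoms. In that case, choose $t_0$ inside the interval at which their number is maximal. For $t$ close to $t_0$, each atom $a\delta_{x_0}$ of $\mu_{t_0}$ is continued by exactly one atom $a_t\delta_{x_t}$. We use test functions that vanish near the other atoms and equal $1$, $x$ and $|x-x_0|^2$ near $x_0$. They show in turn that $a_t=a$, that $x_t$ is Lipschitz, and that
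$$
a|x_t-x_0|^2=2a(1-a)(t-t_0)+O(|t-t_0|^2).
$$
Hence $a=1$ for each atom, and the total mass is an integer.
\end{proof}

\begin{prop}\label{entrance}
Consider a solution on $[0,T]$, with $T>0$ and total mass in $(1,2)$, such that $\mu_T$ has an atom of mass at least $1$. Then there are $C_0$, times $t_n<T$ and points $z_n$ such that $(\mu_{t_n},z_n)$ is $C_0$-regular for all large $n$, with $m$ tending to $0$.
\end{prop}

\begin{proof}
We place the atom at the origin.

\vip
{\it Step 1. The atom has mass $1$.}
Let $a\in[1,2)$ be its mass. We rescale parabolically around $(T,0)$. The rescaled solutions are equi-Lipschitz in time against test functions, and $H_\psi$ is continuous and vanishes at infinity when $\psi\in C_c^\infty$. So a subsequence converges vaguely to a family $(\tilde\mu_t,\tilde\pi_t)_{t\in[-1,0]}$ satisfying the equation, with $\tilde\mu_0=a\delta_0$. Since $|\cG[\chi(y/R)]|\le C/R$, each $\tilde\mu_t$ has mass $a$, and $\tilde\mu_t(y\ge2R)\le C/R$. In particular, this family is a solution.

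\vip
Fix a unit ball so far away that its double always has mass at most $c_1$. If $a\ne1$, Lemma~\ref{pos}-(ii) shows that this ball is charged at some time $t<0$. By Lemma~\ref{pos}-(i), it is still charged at time $0$, which is absurd.

\vip
{\it Step 2. Upper and lower bounds.}
By Step 1, the value of $\cN$ for $\mu_T$ at scale $\tau$ tends to $0$ with $\tau$. At scale $\tau$, Lemma~\ref{expansion} gives $|\dot\cN|\le C\cN/\tau$. Therefore
\begin{equation}\label{small}
\hbox{at scale $\tau$,}\qquad\sup_{T-\tau\le t\le T}\cN(t)\to0\quad\hbox{as }\tau\to0.
\end{equation}
For $t$ close to $T$, we may thus apply Lemma~\ref{pos}-(i) with $R_t=\sqrt{T-t}$ and $z_t=(4R_t,0)$. By Lemma~\ref{pos}-(ii), we can start from a time at which $\la\mu_t,\psi_t\ra>0$. We obtain $p_0>0$ and $c>0$ such that, for $t$ close to $T$,
\begin{equation}\label{lower}
\mu_t\big(3\sqrt{T-t}\le|x|\le5\sqrt{T-t}\big)\ge c(T-t)^{p_0}.
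\end{equation}

{\it Step 3. A recursion.}
Fix $p=p_0+2$ and a small $\delta>0$ depending on $p$. Let $\tau_n=\delta^n$ and $t_n=T-\tau_n$, and put
$$
Z_n(t)=\frac{\la\mu_t,x\chi(y/\tau_n)\ra}{\la\mu_t,\chi(y/\tau_n)\ra},\qquad z_n=Z_n(t_n).
$$
Let $q_n$ and $v_n$ be the values of $\cN_p$ and $V_1$ at time $t_n$, center $z_n$ and scale $\tau_n$. We show that, for large $n$,
\begin{equation}\label{qv}
v_{n+1}=v_n+o(q_n),\qquad q_{n+1}\le\frac12\delta^{p-1}q_n+Cv_n.
\end{equation}

Rescale so that $t_n=0$ and $T=1$, and write $Z=Z_n$ and $q=q_n$. By \eqref{small} and Lemma~\ref{expansion}, $Z$ and $\dot Z$ are $o(1)$ on $[0,1]$. From now on, we compute everything at the moving center $Z(t)$. There $\cN=o(1)$. Moreover $b=O(\cN_p)$, because the cutoffs centered at $0$ and at $Z$ differ only on an annulus. The motion of the center adds $-\dot Z\cdot\la\mu,\nabla\psi\ra=o(\cN_p)$ to the equation, for each radial test function that we use. Hence Lemma~\ref{expansion} and Gronwall's lemma give
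\begin{equation}\label{gron}
\cN_p(t)\le C_pq\qquad\hbox{for }t\in[0,1].
\end{equation}
For each fixed $\sigma_1$, \eqref{I} gives $\int_0^1P\le C_pq/\log(1/\sigma_1)+o(q)$. So $\int_0^1|\Pi|=o(q)$. Let $w(\sigma)=W_\sigma(0)$. By \eqref{Wm}, for each fixed $\sigma\in(0,2]$,
$$
W_\sigma(t)=w(\sigma+t)+o(q),\qquad m_\sigma(t)=-w'(\sigma+t)+o(q).
$$

At time $1$, the measure is a unit atom plus a remainder. By \eqref{basic} and \eqref{gron}, the remainder has mass $O(q)$ in $\{y\le3\}$. So $Z(1)=O(q)$, and $W_\sigma(1)=O(q^2+\sigma q)$ for $\sigma\le1$. Since $|w'|\le Cq$ on $[1,2]$ and $\sigma$ can be taken arbitrarily small,
\begin{equation}\label{w1}
w(1)=o(q),\qquad w'(1)=-v_n+o(q).
\end{equation}

At time $1-\delta$, the new center $z_{n+1}$ is within $O(q)$ of $Z(1-\delta)$. Changing the center accordingly affects our quantities only by $O(q^2)$. We have $W_\delta(1-\delta)=o(q)$ and $m_\delta(1-\delta)=v_n+o(q)$, which gives the first part of \eqref{qv}.

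\vip
In $q_{n+1}$, the region $y>1$ contributes at most $C_p\delta^pq$, and the region $y\le1$ at most $3V_1(1-\delta)/\delta$. By H\"older's inequality, we have on $[1,2]$
$$
|w''|\le\la\mu_0,y^2e^{-y/2}\ra\le Cv_n^{1/3}q^{2/3}.
$$
With \eqref{w1}, this shows that $V_1(1-\delta)\le Cv_n^{1/3}q^{2/3}+o(q)$. We choose $\delta$ such that $C_p\delta\le1/4$, and Young's inequality gives the second part of \eqref{qv}.

\vip
{\it Step 4. Conclusion.}
If $v_n/q_n\to0$, then \eqref{qv} gives $q_n=O(\tau_n^{p-1})$, which contradicts \eqref{lower}. So $\limsup v_n/q_n>0$. By \eqref{qv} again,
$$
\frac{v_{n+1}}{q_{n+1}}\ge\frac{v_n/q_n-o(1)}{1/2+Cv_n/q_n}.
$$
Hence, for small $c>0$, once the inequality $v_n/q_n\ge c$ holds for some large $n$, it holds forever. Thus $q_n\le Cv_n$ for all large $n$, and $v_{n+1}/v_n\to1$.

\vip
We now bound $\cN$ at time $t_n$, center $z_n$ and scale $\tau_n$. Fix $i_0$ large. For $i_0\le i<n$, \eqref{gron} shows that the annulus $\tau_{i+1}\le y\le\tau_i$ has mass at most $Cq_i\le C\delta^{-(n-i)/4}v_n$. Its weight in $\cN$ is at most $C\delta^{(n-i)/2}$. The region $y\ge\tau_{i_0}$ contributes $O(\delta^{n/2})=o(v_n)$, and the rest contributes $O(q_n)$. Therefore $\cN\le Cv_n$.

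\vip
At the same center and scale, $b=O(v_n)$. By \eqref{w1}, $W_1=o(v_n)$ and $m_\sigma=v_n(1+o(1)+O(|\sigma-1|))$ for $\sigma$ near $1$. So the scale $\tau$ of Definition~\ref{reg} is equivalent to $\tau_n$, and $m\sim v_n\to0$. The pair $(\mu_{t_n},z_n)$ is thus $C_0$-regular, for some $C_0$ and all large $n$.
\end{proof}

\section{Conclusion}\label{concl}

\begin{proof}[Proof of Theorem~\ref{main}]
The conclusions become weaker as $h$ decreases. Arguing by contradiction, it suffices to show that any sequence of values of $N$ has a subsequence along which they hold, for some fixed $h$, with probability at least $1-\beta$.

\vip
{\it Step 1. Compactness.}
Let $\mu^N_t$ be the measure of the particle system, frozen after the life-time $\zeta_N$. In \eqref{lin}, the drift is bounded by $C\|\nabla^2\psi\|_\infty$ and the martingale tends to $0$. Taking $\psi=\chi(y/R)$ shows that no mass escapes to infinity. Hence the triples $(\mu^N,\un_{t<\zeta_N}\pi^N_t\dd t,\zeta_N)$ are tight, with $\zeta_N\in[0,\infty]$. By Skorokhod's theorem, we may assume that they converge a.s. along a subsequence, locally uniformly in time for $\mu^N$. Since $H_\psi$ is bounded and continuous, the limit is a.s. a solution up to time $\zeta_\infty=\lim\zeta_N$, with mass $\theta/2$.

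\vip
We check that $\zeta_\infty<\infty$. The function $\psi_R=R(1-e^{-y/R})$ satisfies $|\nabla^2\psi_R-{\rm Id}|\le C\psi_R/R$, whence
$$
\cG\psi_R\le-\frac\theta2\Big(\frac\theta2-1\Big)+\frac CR\la\mu,\psi_R\ra.
$$
As $\la\mu_0,\psi_R\ra=o(R)$, for large $R$ the nonnegative quantity $\la\mu_t,\psi_R\ra$ decreases at least linearly in time. So $\zeta_\infty<\infty$.

\vip
By (F1), $\mu_{\zeta_\infty}$ has an atom of mass at least $1$. Let $T\le\zeta_\infty$ be the first time at which such an atom exists. The mass of the largest atom is upper semicontinuous, so this time is attained. It is positive by our assumption on the initial data.

\vip
{\it Step 2. A regular configuration.}
We apply Proposition~\ref{entrance} on $[0,T]$, and recall that regularity is an open condition. We first choose a deterministic $C_0\ge6$, then $\bar m$ as in Proposition~\ref{prepared}, then $c_0>0$ and a finite set $\mathcal Q\subset\rr_+\times\rr^2$. This can be done so that, with probability at least $1-\beta/2$, some $(t_0,z_0)\in\mathcal Q$ satisfies the following: $t_0<T$, and $(\mu_{t_0},z_0)$ is $C_0$-regular with $c_0<m<\bar m$ and $c_0<\tau<1/c_0$.

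\vip
On this event and for large $N$, we have $t_0<\zeta_N$, and $(\mu^N_{t_0},z_0)$ has the same properties. Moreover, the atoms of $\mu_t$ stay bounded away from $1$ for $t\le t_0$. So for large $N$, no $k_0-2$ particles coincide before $t_0$, and by (F2) no three particles do. It remains to apply Proposition~\ref{prepared} to each of the finitely many elements of $\mathcal Q$.
\end{proof}

\end{document}
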